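\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{step}{}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\X{\mathcal X}
\def\I{\mathcal I}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\pp{\mathfrak p}
\def\bb{\mathfrak b}
\def\tw{\mathfrak t}
\def\res{\mathord{\upharpoonright}}
\def\MA{\mathrm{MA}_{\omega_1}}
\def\PR{\mathrm{Pr}}
\DeclareMathOperator{\osc}{osc}

\title{Todorcevic's problem on towers and S-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
A question going back to Todorcevic (1989) asks whether a tower of length $\omega_1$ yields a coloring with the property $\PR_1(\omega_1,2,\omega)$. We show that it does, and even yields $\PR_0(\omega_1,\omega_1,\omega)$. Hence $\pp=\omega_1$ implies that there is a strong S-space, and under the P-ideal dichotomy there are no S-spaces if and only if $\pp>\omega_1$.
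\end{abstract}

Horn and Tarski \cite{HT} considered orderings which are countable unions of sets without infinite antichains. These are the \emph{$\sigma$-finite cc} orderings, and Th\"ummel \cite{Th} proved that they need not be $\sigma$-bounded cc. Under Martin's axiom $\MA$ neither condition differs from the ccc on orderings of size $\omega_1$. A standard way to separate them from the ccc at this size goes back to Galvin \cite{Ga} and uses the following colorings (the notation is Shelah's \cite{Sh}).

\begin{definition}
A \emph{block family} is an uncountable family of pairwise disjoint nonempty finite subsets of $\omega_1$, all of the same size. We write $a(i)$ for the $i$-th element of $a$, and $a<b$ for $\max a<\min b$. A coloring $c:[\omega_1]^2\to\kappa$ witnesses
\begin{itemize}
\item[(i)] $\PR_1(\omega_1,\kappa,\omega)$ if for every block family $\A$ and every $h<\kappa$ there are $a<b$ in $\A$ such that $c(\alpha,\beta)=h$ for all $\alpha\in a$ and $\beta\in b$;
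\item[(ii)] $\PR_0(\omega_1,\kappa,\omega)$ if for every block family $\A$ of $m$-element sets and every $H:m\times m\to\kappa$ there are $a<b$ in $\A$ such that $c(a(i),b(j))=H(i,j)$ for all $i,j<m$.
\end{itemize}
\end{definition}

If the size of the blocks is bounded in advance, colorings as in (i) exist in ZFC, by Peng and Wu \cite{PW18}. For blocks of all sizes, $\MA$ refutes them. Galvin obtained one from CH, and Todorcevic \cite{To89} from $\bb=\omega_1$, where $\bb$ is the least size of an unbounded family in $({}^\omega\omega,<^*)$.

Recall that $\pp$ is the least size of a family of subsets of $\omega$ which has infinite finite intersections but no infinite pseudo-intersection. A \emph{tower} is such a family which is well-ordered by $\supseteq^*$, and $\tw$ is the least length of a tower. We have $\pp\le\tw\le\bb$. By Rothberger \cite{Ro}, $\pp=\omega_1$ if and only if $\tw=\omega_1$. By Bell \cite{Be}, this happens if and only if $\MA$ fails for some $\sigma$-centered ordering. The next question is implicit in \cite[1.5]{To89} and is stated by Peng in \cite{Pe2}:

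\medskip

\noindent{\bf Problem: S. Todorcevic 1989} \cite{To89}
{\it Does $\tw=\omega_1$ imply $\PR_1(\omega_1,2,\omega)$?}

\medskip

The problem has a topological side. An \emph{S-space} is a regular hereditarily separable space which is not Lindel\"of, and an \emph{L-space} is a regular hereditarily Lindel\"of space which is not separable. Such a space is \emph{strong} if all its finite powers have the same hereditary property. There are no strong ones under $\MA$ (Kunen \cite{Ku77}), while $\bb=\omega_1$ gives an S-space \cite{To89}. Todorcevic proved that the P-ideal dichotomy PID together with $\pp>\omega_1$ excludes all S-spaces, and asked whether, under PID, the two statements are equivalent (see \cite{To11}).

Counterexamples were sought by forcing with a Suslin tree $S$ over a model of a forcing axiom, since $S$ always forces $\tw=\omega_1$ \cite{Fa}. Peng and Wu \cite{PW24} built one model of this kind in which $\PR_1(\omega_1,2,\omega)$ nevertheless holds. Peng \cite{Pe2} obtained the same conclusion for a complete coherent $S$ from a thin Kurepa family in the ground model, and asked about the models known as $\mathrm{PFA}(S)[S]$. We will show that the tower alone is enough.

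\begin{theorem}\label{main}
If $\pp=\omega_1$, then $\PR_0(\omega_1,\omega_1,\omega)$ holds.
\end{theorem}

\begin{theorem}\label{objects}
Assume $\pp=\omega_1$.
\begin{itemize}
\item[(i)] There are a strong S-space and a strong L-space.
\item[(ii)] There is a partition of $[\omega_1]^2$ into two colors without an uncountable homogeneous set, such that for each color the ordering of finite homogeneous sets is ccc in all finite powers but is not $\sigma$-finite cc.
\end{itemize}
\end{theorem}

\begin{theorem}\label{pid}
Under PID the following are equivalent: $\pp>\omega_1$; there are no S-spaces; there are no strong S-spaces.
\end{theorem}

In particular, there is a strong S-space whenever $2^\omega<2^{\omega_1}$, and there is one in every extension by a Suslin tree. Put the other way round, the nonexistence of S-spaces implies $\MA$ for $\sigma$-centered orderings. By Theorem \ref{objects}(ii), so does the statement $\mathcal K_2$ that a partition of $[\omega_1]^2$ has an uncountable $0$-homogeneous set whenever its finite $0$-homogeneous sets form a ccc ordering. This statement comes from the work of Todorcevic and Veli\v ckovi\'c \cite{TV}, and Peng \cite{Pe1} showed that it does not imply the full $\MA$.

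\medskip

The construction uses coherent sequences as in \cite{To87}. Claim \ref{oscillation} is a variant of Moore's oscillation theorem \cite{Mo}, and Claim \ref{decode} is a version, for several block sizes at once, of the theorem of Peng and Wu. We prove both in the form we need. They allow a pair of ordinals to read a prescribed message at any level $n<\omega$ which is large compared with the size of the blocks and is fixed in advance. But a pair has many levels and cannot tell which of them are of this kind. The new ingredient is Definition \ref{coloring}, where the tower selects such a level.

Fix injections $e_\beta:\beta+1\to\omega$ for $\beta<\omega_1$ such that $e_\beta(\beta)=0$ and, for $\alpha<\beta$, the functions $e_\alpha$ and $e_\beta$ differ at only finitely many points of $\alpha$ (see \cite[II.5]{Ku80}). For each $\delta<\omega_1$ there are then only countably many restrictions $e_\beta\res\delta$ with $\beta\ge\delta$.

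\begin{definition}
Let $f,f'$ be integer-valued functions on the same set of ordinals which differ at finitely many points. The word $w(f,f')$ lists the signs of $f'(\xi)-f(\xi)$ at these points $\xi$, taken in increasing order. For $\alpha<\beta$ let $\osc(\alpha,\beta)$ be the number of sign changes in $w(e_\alpha\res\alpha,e_\beta\res\alpha)$.
\end{definition}

Note that $\osc(\alpha,\beta)$ depends only on $\alpha$ and $e_\beta\res\alpha$.

\begin{claim}\label{oscillation}
Let $\A,\B$ be block families and $Q\ge1$ an integer. There are $a\in\A$ and $b_t\in\B$ for $t<Q$ such that $a<b_t$ and
$$\osc(\alpha,b_t(j))\equiv\osc(\alpha,b_0(j))+2t\pmod Q$$
for all $t<Q$, $\alpha\in a$ and $j<|b_0|$.
\end{claim}
\begin{proof}
Consider uncountable families $\X$ of finite sequences of countable ordinals, of a fixed length and with pairwise disjoint ranges. Call $\X$ \emph{aligned at $\eta$} if
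\begin{itemize}
\item[(a)] all entries are above $\eta$, and $e_{x(i)}\res\eta$ depends on $i$ but not on $x\in\X$;
\item[(b)] for every $\delta>\eta$, all but countably many $x\in\X$ have the property that their entries are above $\delta$ and the functions $e_{x(i)}$ agree with each other on $[\eta,\delta)$.
\end{itemize}
Every such $\X$ has an uncountable subfamily which is aligned at an ordinal as large as we wish. Indeed, attach to $x$ the finite set of points below all its entries at which two of the $e_{x(i)}$ differ. Thin $\X$ out so that these sets form a $\Delta$-system. Any $\eta$ above the root gives (b), and a further thinning gives (a).

Suppose that $\X$ is aligned at $\eta$. We find $\eta'>\eta$, functions $f^0,f^1,f^2$ on $[\eta,\eta')$, and a family $\X'$ aligned at $\eta'$ such that
\begin{itemize}
\item[(c)] each member of $\X'$ is a concatenation of three members $x^0,x^1,x^2$ of $\X$, and $e_\beta\res[\eta,\eta')=f^p$ for every entry $\beta$ of $x^p$;
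\item[(d)] the words $w(f^0,f^1)$ and $w(f^1,f^2)$ are nonempty and have the same first sign, the same last sign, and the same number of sign changes modulo $Q$.
\end{itemize}
By Ramsey's theorem choose $K$ such that every coloring of $[K]^2$ with $4Q$ colors has a monochromatic triangle. By (b), for each $\xi\ge\eta$ there is an $n(\xi)$ such that uncountably many $x\in\X$ satisfy $e_{x(i)}(\xi)=n(\xi)$ for all $i$. Take distinct $\xi_0,\dots,\xi_{K-1}$ with the same value $n=n(\xi_p)$. Form uncountably many pairwise disjoint concatenations of members $x^0,\dots,x^{K-1}$ of $\X$, where $e_\beta(\xi_p)=n$ for all entries $\beta$ of $x^p$. Pass to a subfamily aligned at some $\eta'$ above all the $\xi_p$. By (b) for $\X$, after discarding countably many concatenations, all entries of $x^p$ give the same function $f^p$ on $[\eta,\eta')$. By (a) this function does not depend on the concatenation. The $f^p$ are injective and $f^p(\xi_p)=n$, so they are distinct. Color a pair $p<p'$ by the three data of $w(f^p,f^{p'})$ listed in (d), and keep only the three indices of a monochromatic triangle. This gives (c) and (d).

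Start now with a family $\X_0$, aligned at some $\eta_0$, of concatenations of an element of $\A$ and an element of $\B$. Apply the last paragraph $L=2Q+1$ times. We obtain ordinals $\eta_0<\dots<\eta_L$, functions $f^p_s$ on $[\eta_s,\eta_{s+1})$, and a family $\X_L$ aligned at $\eta_L$. A member of $\X_L$ is an array of elements $x_u\in\X_0$ indexed by $u\in{}^L3$, and
$$e_\beta\res[\eta_s,\eta_{s+1})=f_s^{u(s)}\qquad\text{for all $s<L$ and all entries $\beta$ of $x_u$.}$$
Take one such array and let $a$ be the $\A$-part of $x_{(1,\dots,1)}$. By (b) take a second array $(y_u)$ whose entries lie above $a$ and whose functions all agree on $[\eta_L,\max a)$. Let $b^u$ be the $\B$-part of $y_u$.

For $u\in{}^L\{0,2\}$, $\alpha\in a$ and $\beta=b^u(j)$ we have
$$w(e_\alpha\res\alpha,e_\beta\res\alpha)=v\,w_0^{u(0)}\cdots w_{L-1}^{u(L-1)}\,v',\qquad\text{where }w_s^p=w(f_s^1,f_s^p).$$
The words $v$ and $v'$ come from $\eta_0$ and from $[\eta_L,\alpha)$. They depend on $\alpha$ and $j$, but not on $u$. By (d), the words $w_s^0$ and $w_s^2$ have opposite first signs, opposite last signs, and the same number of sign changes modulo $Q$. So we can choose $u_0\in{}^L\{0,2\}$ such that no sign change occurs at a junction between two consecutive words $w_s^{u_0(s)}$. Let $u_t$ arise from $u_0$ by interchanging $0$ and $2$ at the places $1,3,\dots,2t-1$. Each interchange creates sign changes at two junctions, and the first and the last place are not touched. Hence $b_t=b^{u_t}$ is as required.
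\end{proof}

From now on assume $\pp=\omega_1$. The assumption enters only through the following sets $T_\eta$, which we call \emph{tests}.

\begin{claim}\label{tests}
There are a function $g:\omega\to\omega$ and sets $T_\eta\subseteq\omega\times\omega\times\omega$ for $\eta<\omega_1$ with the following properties.
\begin{itemize}
\item[(T1)] Let $F\subseteq\omega_1$ be finite. For every sufficiently large $n$ there is a $k\le g(n)$ such that $(n,k,y)\in\bigcap_{\eta\in F}T_\eta$ for all sufficiently large $y$.
\item[(T2)] Let $K_l$, $l<\omega$, be nonempty finite sets of triples, of bounded size, such that the least first coordinate in $K_l$ tends to infinity with $l$. Then for every sufficiently large $\eta<\omega_1$ there are infinitely many $l$ with $K_l\cap T_\eta=\emptyset$.
\end{itemize}
\end{claim}
\begin{proof}
Suppose first that $\bb>\omega_1$. Take a tower $\{A_\eta\}_{\eta<\omega_1}$ and put
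$$T_\eta=\{(n,k,y):n+k\in A_\eta\}.$$
For finite $F$, consider the function which sends $n$ to the least $k$ with $n+k\in\bigcap_{\eta\in F}A_\eta$. There are at most $\omega_1$ such functions, and any $g$ which eventually dominates each of them satisfies (T1).

For (T2) list the sums $n+k$ of the triples in $K_l$ as $z^0_l,\dots,z^{r-1}_l$, with repetitions if necessary. Each sequence $(z^i_l)_l$ tends to infinity. Let $L_0=\omega$. If $L_i$ is infinite, the infinite set $\{z^i_l:l\in L_i\}$ is not almost contained in some $A_{\zeta_i}$, so that $L_{i+1}=\{l\in L_i:z_l^i\notin A_{\zeta_i}\}$ is infinite. If $\eta$ is above all the $\zeta_i$, then $A_\eta\subseteq^*A_{\zeta_i}$ for all $i<r$. Hence $K_l\cap T_\eta=\emptyset$ for all but finitely many $l\in L_r$.

Suppose now that $\bb=\omega_1$. Take an unbounded $<^*$-increasing sequence $\{f_\eta\}_{\eta<\omega_1}$ of increasing functions, let $g=0$ and put
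$$T_\eta=\{(n,k,y):f_\eta(n)\le y\}.$$
Then (T1) is clear. For (T2) let $l(x)$ be the least $l$ such that all first coordinates in $K_l$ are at least $x$, and let $f(x)$ be the largest third coordinate in $K_{l(x)}$. For all large $\eta$ there are infinitely many $x$ with $f_\eta(x)>f(x)$. For these $x$ the set $K_{l(x)}$ is disjoint from $T_\eta$, and $l(x)$ tends to infinity with $x$.
\end{proof}

Let $V_n=\{0,\dots,g(n)\}\times\{0,\dots,n\}$. Choose distinct odd primes $q_n$ and functions $\varphi_n:\Z/q_n\Z\to V_n$ such that
\begin{equation}\label{phi}
\begin{minipage}{0.82\textwidth}
for every set $O$ of at most $n$ residues and every $v\in V_n$, the function $\varphi_n$ has the constant value $v$ on some translate of $O$.
\end{minipage}
\end{equation}
Such functions exist. For $n\ge1$, a nonempty set of at most $n$ residues modulo $q$ has at least $q/n^2$ pairwise disjoint translates. A uniformly random function therefore violates (\ref{phi}) with probability at most
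$$|V_n|\,q^n\,(1-|V_n|^{-n})^{q/n^2},$$
which is less than $1$ for large $q$. For $\alpha<\beta$ put
$$d_n(\alpha,\beta)=\varphi_n(\osc(\alpha,\beta)\bmod q_n).$$

\begin{claim}\label{decode}
Let $\A$ and $\B$ be block families of sets of size $m$ and $m'$, respectively. Let $I$ be a finite set of integers $n\ge mm'$, and let $v_n\in V_n$ for $n\in I$. There are $a\in\A$ and $b\in\B$ such that $a<b$ and $d_n(\alpha,\beta)=v_n$ for all $n\in I$, $\alpha\in a$ and $\beta\in b$.
\end{claim}
\begin{proof}
Apply Claim \ref{oscillation} with $Q=\prod_{n\in I}q_n$. The set $O=\{\osc(\alpha,\beta):\alpha\in a,\ \beta\in b_0\}$ has at most $mm'$ elements. By (\ref{phi}), for each $n\in I$ there is a $t_n$ such that $\varphi_n$ is constantly $v_n$ on the residues of $O+t_n$. By the Chinese remainder theorem there is a $t<Q$ with $2t\equiv t_n\pmod{q_n}$ for all $n\in I$. Take $b=b_t$.
\end{proof}

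We can now define the coloring.

\begin{definition}\label{coloring}
Let $\alpha<\beta<\omega_1$. An ordinal $\eta\in[\alpha,\beta]$ is a \emph{record} of $(\alpha,\beta)$ if $e_\beta(\eta)<e_\beta(\xi)$ for all $\xi\in[\alpha,\eta)$. Its \emph{level} is $e_\beta(\eta)$. As the records increase their levels decrease, so they form a finite set $R(\alpha,\beta)$, which contains $\alpha$ and $\beta$.

If $\eta$ is a record of level $n$ and $d_n(\alpha,\beta)=(k,h)$, then $\eta$ \emph{issues the ticket} $(n,k,e_\beta(\alpha))$ \emph{with color} $h$.

Run through the records in increasing order, starting with the ticket issued by $\alpha$. At each later record $\eta$, keep the present ticket if it belongs to $T_\eta$. Otherwise replace it by the ticket issued by $\eta$. Let $c(\alpha,\beta)$ be the color of the ticket held at the end.
\end{definition}

Two facts are immediate from the definition. First, if $\nu\in R(\alpha,\beta)$ and $\nu<\beta$, then the records of $(\alpha,\beta)$ from $\nu$ on are exactly those of $(\nu,\beta)$. Second, for $\alpha<\delta\le\beta$ the part of the run below $\delta$ depends only on $\alpha$ and $e_\beta\res\delta$.

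\begin{claim}\label{pr1}
The coloring $c$ witnesses $\PR_1(\omega_1,\omega,\omega)$.
\end{claim}
\begin{proof}
Let $\A$ be a block family of $m$-element sets and let $h<\omega$. We are going to find $a,b\in\A$ and ordinals $\delta,\mu,\nu$ with
$$a<\delta<\mu<\nu<b$$
such that $\delta,\mu,\nu$ are records of all pairs in $a\times b$. The ticket brought from below $\delta$ will fail the test $T_\mu$. The tickets issued in $[\delta,\nu)$ will have color $h$ and will pass all tests from $\nu$ on.

We repeatedly use the pressing down lemma together with the fact that $e_\beta$ takes values $\le n$ at only finitely many points.

\begin{step}
The records from $\nu$ on.
\end{step}
For each limit ordinal $\nu<\omega_1$ choose $b_\nu\in\A$ with $\nu<\min b_\nu$, and put $F_\nu=\bigcup_{\beta\in b_\nu}R(\nu,\beta)$. Choose an integer $N_\nu$ which is at least $h$, $m(m+1)$ and all $e_\beta(\nu)$ for $\beta\in b_\nu$, and so large that the conclusion of (T1) holds for $F_\nu$ and every $n>N_\nu$. By pressing down there are a stationary set $E$, an integer $N$ and an ordinal $\gamma<\min E$ such that for $\nu\in E$ we have $N_\nu=N$ and
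\begin{equation}\label{gap}
e_\beta(\xi)>N\ge e_\beta(\nu)\qquad\text{for all }\beta\in b_\nu\text{ and }\xi\in[\gamma,\nu).
\end{equation}

\begin{step}
The record $\mu$.
\end{step}
For each limit $\mu>\gamma$ choose $\nu(\mu)\in E$ above $\mu$, and write $b^\mu=b_{\nu(\mu)}$ and $F^\mu=F_{\nu(\mu)}$. By pressing down there are a stationary set $M$ and an ordinal $\gamma'$ with $\gamma\le\gamma'<\min M$ such that $e_\beta(\xi)>e_\beta(\mu)$ for all $\mu\in M$, $\beta\in b^\mu$ and $\xi\in[\gamma',\mu)$. Together with (\ref{gap}) this gives, for $\mu\in M$, $\beta\in b^\mu$ and $\alpha\in[\gamma',\mu)$:
\begin{equation}\label{records}
\begin{minipage}{0.82\textwidth}
$\mu$ and $\nu(\mu)$ are records of $(\alpha,\beta)$. All records below $\nu(\mu)$ have level greater than $N$, and all other records belong to $F^\mu$.
\end{minipage}
\end{equation}

\begin{step}
The record $\delta$ and the lower blocks.
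\end{step}
For each limit $\delta>\gamma'$ choose an uncountable set $M_\delta\subseteq M\setminus(\delta+1)$ such that for every $j<m$ the function $e_{b^\mu(j)}\res(\delta+1)$ is the same for all $\mu\in M_\delta$. Let $N'_\delta$ be the largest of the $m$ values these functions take at $\delta$. By the choice of $N$ we can shrink $M_\delta$, keeping it uncountable, and find $k^\delta_n\le g(n)$ for $N<n\le N'_\delta$ such that for every $\mu\in M_\delta$ and each of these $n$,
\begin{equation}\label{pass}
(n,k_n^\delta,y)\in\bigcap_{\eta\in F^\mu}T_\eta\qquad\text{for all sufficiently large }y.
\end{equation}
Say that $a\in\A$ is \emph{suitable for $\delta$} if $a\subseteq\delta$ and
$$d_n(\alpha,\beta)=(k_n^\delta,h)\qquad\text{whenever }N<n\le N'_\delta,\ \alpha\in a,\ \beta\in b^\mu.$$
Here $\mu$ is any element of $M_\delta$. Its choice does not matter, because $d_n(\alpha,\beta)$ depends only on $\alpha$ and $e_\beta\res\alpha$.

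There is a $\delta$ for which the minima of the suitable sets are cofinal in $\delta$. If not, pressing down gives an ordinal $\gamma''$ and a stationary set $D$ such that no $a$ with $\min a>\gamma''$ is suitable for any $\delta\in D$. We may assume that $N'_\delta$ and the numbers $k_n^\delta$ do not depend on $\delta\in D$. Pick $\mu_\delta\in M_\delta$, and thin $D$ out so that the sets $\{\delta\}\cup b^{\mu_\delta}$ form a block family $\B$. Apply Claim \ref{decode} to $\{a\in\A:\min a>\gamma''\}$ and $\B$, with the values $(k_n^\delta,h)$ for $N<n\le N'_\delta$. This is allowed since $N\ge m(m+1)$ and $N\ge h$. The resulting set $a$ lies below $\{\delta\}\cup b^{\mu_\delta}$ for some $\delta\in D$, and is suitable for this $\delta$. This is a contradiction.

Fix a $\delta$ as just found, and suitable sets $a_l$, $l<\omega$, whose minima converge to $\delta$. We can take them above $\gamma'$ and so close to $\delta$ that $e_\beta(\xi)>N'_\delta$ for all $\xi\in[\min a_l,\delta)$, $\mu\in M_\delta$ and $\beta\in b^\mu$. Then $\delta$ is a record of every pair in $a_l\times b^\mu$, and its level is at most $N'_\delta$.

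\begin{step}
The choice of the upper block.
\end{step}
For $\alpha\in a_l$ and $j<m$ let $\tau(\alpha,j)$ be the ticket which the run for $(\alpha,b^\mu(j))$ holds after it has passed through all records below $\delta$. This ticket is the same for all $\mu\in M_\delta$. Let
$$K_l=\{\tau(\alpha,j):\alpha\in a_l,\ j<m\}.$$
We have $|K_l|\le m^2$. The first coordinate of a ticket in $K_l$ is a value taken on $[\min a_l,\delta)$ by one of $m$ fixed injections. Hence the least first coordinate in $K_l$ tends to infinity. Since $M_\delta$ is uncountable, (T2) gives a $\mu\in M_\delta$ such that $K_l\cap T_\mu=\emptyset$ for infinitely many $l$. Put $b=b^\mu$ and $\nu=\nu(\mu)$.

The least of the numbers $e_\beta(\alpha)$, for $\alpha\in a_l$ and $\beta\in b$, also tends to infinity with $l$. So we can fix an $l$ such that $K_l\cap T_\mu=\emptyset$ and each of these numbers is large enough to serve as $y$ in (\ref{pass}), for this $\mu$ and all $n$ with $N<n\le N'_\delta$. Put $a=a_l$.

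Let $\alpha\in a$ and $\beta\in b$, and follow the run for $(\alpha,\beta)$. It arrives at $\delta$ with a ticket from $K_l$. By (\ref{records}) the ordinal $\mu$ is a record, and the ticket is not in $T_\mu$. So it is replaced at $\mu$ at the latest. Consequently, the ticket with which the run arrives at $\nu$ was issued by a record in $[\delta,\nu)$. The level $n$ of this record is greater than $N$ by (\ref{records}). It is at most the level of $\delta$, hence at most $N'_\delta$. As $a$ is suitable, the ticket is $(n,k_n^\delta,e_\beta(\alpha))$ and has color $h$. The remaining records belong to $F^\mu$, so by (\ref{pass}) this ticket is kept to the end. Therefore $c(\alpha,\beta)=h$.
\end{proof}

The passage from constant colors to arbitrary patterns is a standard one (compare \cite{Sh}). It completes the proof of Theorem \ref{main}.

\begin{claim}
There is a coloring $c^*$ which witnesses $\PR_0(\omega_1,\omega_1,\omega)$.
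\end{claim}
\begin{proof}
Fix distinct $r_\alpha\in{}^\omega2$ for $\alpha<\omega_1$. Enumerate as $\{G_h\}_{h<\omega}$ all functions ${}^p2\times{}^p2\to\omega$, for all $p<\omega$, and let $p(h)$ be the $p$ belonging to $G_h$. For $\alpha<\beta$ and $h=c(\alpha,\beta)$ put
$$c^*(\alpha,\beta)=e_\beta^{-1}\big(G_h(r_\alpha\res p(h),r_\beta\res p(h))\big)$$
if this is defined, and $c^*(\alpha,\beta)=0$ otherwise.

Let $\A$ be a block family of $m$-element sets and let $H:m\times m\to\omega_1$. After thinning out, all members of $\A$ lie above the range of $H$, and the numbers $n_{ij}=e_{b(j)}(H(i,j))$ do not depend on $b\in\A$. We may also assume that for some $p$ the sequences $s_j=r_{b(j)}\res p$, $j<m$, are distinct and do not depend on $b$. Choose $h$ with $p(h)=p$ and $G_h(s_i,s_j)=n_{ij}$ for all $i,j<m$. By Claim \ref{pr1} there are $a<b$ in $\A$ such that $c$ is constantly $h$ on $a\times b$. Then $c^*(a(i),b(j))=H(i,j)$ for all $i,j<m$.
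\end{proof}

The other two theorems follow from Theorem \ref{main} by known arguments (see \cite{Roi}, \cite{Ga} and \cite{To11}), which we include for completeness.

\begin{proof}[Proof of Theorem \ref{objects}]
Let $\pi=\min(c^*,1)$. This coloring witnesses $\PR_0(\omega_1,2,\omega)$.

(i) Define $x_\alpha\in{}^{\omega_1}2$ by $x_\alpha(\beta)=0$ for $\beta<\alpha$, $x_\alpha(\alpha)=1$, and $x_\alpha(\beta)=\pi(\alpha,\beta)$ for $\beta>\alpha$. Let $X=\{x_\alpha:\alpha<\omega_1\}$ carry the topology of the Cantor cube. The countable open sets $\{x\in X:x(\beta)=1\}$ cover $X$, so $X$ is not Lindel\"of.

Suppose that $X^n$ is not hereditarily separable. Then there are points $z_\xi\in X^n$ with neighborhoods $U_\xi$, for $\xi<\omega_1$, such that $z_\xi\notin U_\zeta$ whenever $\xi<\zeta$. We may assume that $U_\xi$ consists of the points whose entries agree with the corresponding entries of $z_\xi$ on a finite set $u_\xi\subseteq\omega_1$, and that $u_\xi$ contains the indices of the entries of $z_\xi$. After thinning out, $u_\xi=r\cup b_\xi$, where the $b_\xi$ form a block family and $r<b_\xi<b_\zeta$ for $\xi<\zeta$ (the root $r$ may be empty). We may further assume that the increasing bijection from $u_\xi$ onto $u_\zeta$ carries the indices of the entries of $z_\xi$ to those of $z_\zeta$, and that $H(i,j)=x_{b_\xi(i)}(b_\xi(j))$ does not depend on $\xi$.

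Take $\xi<\zeta$ with $\pi(b_\xi(i),b_\zeta(j))=H(i,j)$ for all $i,j$. Then $x_{b_\xi(i)}$ and $x_{b_\zeta(i)}$ agree on $b_\zeta$, and both vanish on $r$. The entries indexed by elements of $r$ are the same in $z_\xi$ and $z_\zeta$. Thus $z_\xi\in U_\zeta$, a contradiction. So $X$ is a strong S-space.

For the L-space let $y_\beta(\alpha)=\pi(\alpha,\beta)$ for $\alpha<\beta$, $y_\beta(\beta)=1$, and $y_\beta(\alpha)=0$ for $\alpha>\beta$. The space $Y=\{y_\beta:\beta<\omega_1\}$ is not separable, since countably many of its points all vanish at some $\beta$, whereas $y_\beta(\beta)=1$. If $Y^n$ were not hereditarily Lindel\"of, there would be $z_\xi\in U_\xi$ with $z_\zeta\notin U_\xi$ for $\xi<\zeta$. Thin out as before, arranging now that neither $y_{b_\xi(j)}\res r$ nor $H(i,j)=y_{b_\xi(j)}(b_\xi(i))$ depends on $\xi$. A pair $\xi<\zeta$ which realizes $H$ then satisfies $z_\zeta\in U_\xi$, a contradiction.

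(ii) Every uncountable set contains pairs of both colors. For $i<2$ let $\P_i$ consist of the finite sets on whose pairs $\pi$ is constantly $i$, ordered by reverse inclusion. Given uncountably many elements of $\P_i^n$, thin them out so that the unions of their coordinates form a $\Delta$-system with petals of equal size, and each coordinate has a fixed intersection with the root. There are two petals between which $\pi$ is constantly $i$, and the corresponding elements are compatible. Hence $\P_i^n$ is ccc.

If $\P_i$ were $\sigma$-finite cc, some uncountable set of singletons would contain no infinite antichain. The relation $\omega_1\to(\omega_1,\omega)^2$ of Dushnik and Miller \cite{DM} would then give an uncountable set homogeneous in color $i$, which is impossible.
\end{proof}

Recall that an ideal $\I$ of countable subsets of a set $Z$, containing the finite sets, is a \emph{P-ideal} if any countably many of its members are almost contained in a single member. PID states that for every P-ideal either some uncountable set has all its countable subsets in $\I$, or $Z$ is a countable union of sets which have no infinite subset in $\I$.

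\begin{proof}[Proof of Theorem \ref{pid}]
If there are no S-spaces, then there are no strong ones, and this implies $\pp>\omega_1$ by Theorem \ref{objects}. The remaining implication is Todorcevic's.

Assume PID and $\pp>\omega_1$, and suppose that there is an S-space. It has a subspace which we can identify with $\omega_1$ in such a way that initial segments are open. We work in this subspace. By regularity each $\alpha$ has a countable closed neighborhood $C_\alpha$. Let $\I$ consist of the countable sets which meet every $C_\alpha$ in a finite set. Since $\bb>\omega_1$, this is a P-ideal.

An uncountable set with all its countable subsets in $\I$ would be discrete, contrary to hereditary separability. So by PID some uncountable set $Y$ has no infinite subset in $\I$. Let $W$ be a countable dense subset of $Y$. A union of finitely many $C_\alpha$ and a finite set is closed and countable, so it cannot contain $W$. Hence the sets $W\setminus C_\alpha$ have infinite finite intersections. As $\pp>\omega_1$, they have an infinite pseudo-intersection contained in $W$. This is an infinite subset of $Y$ which belongs to $\I$, a contradiction.
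\end{proof}

\end{document}
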